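\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\U}{{\mathfrak U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}

\title{A Necessary and Sufficient Condition for Uniform Sublevel Estimates of Form-Valued Functions, with Applications to Radon-like Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u(t)$ be a smooth family of decomposable $p$-forms. Gressman gave a sufficient condition, for Nash families admitting a block decomposition, under which a weighted integral of $\|u(t)\|_\omega^{-\tau}$ is bounded uniformly over all bases $\omega$ of volume one. This paper gives a necessary and sufficient condition, of Hilbert--Mumford type, for such a bound to hold with a weight of full support. It applies to every smooth $u$ and requires no block decomposition. The critical exponent is rational and the estimate holds at that exponent. For Nash $u$ we also decide when there is a largest weight and construct it. As applications, we find the best exponent in Oberlin's curvature condition for every analytic submanifold, and the exact range of $L^r\to L^{rn/k}$ estimates near generic points for every polynomial Radon-like transform.
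\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^d$ be open and nonempty, let $1\le p<q$, and let $V=\R^q$, with elements of $V^*$ written as rows. Throughout, $u:\Omega\to\Lambda^p(V^*)$ is smooth, decomposable, and nowhere zero. A matrix $\omega$ with columns $\omega^1,\ldots,\omega^q$ and $|\det\omega|=1$ determines the norm
\[ \|u\|_\omega^2:=\sum_{j_1<\cdots<j_p}|u(\omega^{j_1},\ldots,\omega^{j_p})|^2 . \]
Given $\tau>0$, a nonnegative Borel function $w$ will be called a \emph{$\tau$-admissible weight} when
\begin{equation}\label{adm}
[w]_\tau:=\sup_{|\det\omega|=1}\int_\Omega\frac{w(t)\,dt}{\|u(t)\|_\omega^{\tau}}<\infty .
\end{equation}
Integrals of this kind govern the $L^p$-improving properties of Radon-like transforms \cite{testing}. They are vector-valued relatives of the uniform sublevel set estimates studied by Carbery, Christ, and Wright \cite{ccw}.

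In \cite{sublevel}, Gressman set out to find local conditions on $u$ which produce admissible weights. His main theorem does so under three assumptions: $u$ is a Nash function, it admits a block decomposition, and the leading Taylor terms of the blocks satisfy a semistability inequality. That theorem has no converse, and Section~\ref{heat} exhibits simple polynomial $u$ which have admissible weights but for which it produces none. Necessary and sufficient conditions have been obtained in maximally nondegenerate situations, both for Oberlin's curvature condition \cite{oberlin,affine} and for Radon-like transforms \cite{curvature,sublevel}. Rose \cite{rose} has recently verified a multilinear version of \eqref{adm} for averages over hypersurfaces under a condition of rotational curvature type. The purpose of this paper is to find the admissible exponents for an arbitrary $u$.

\subsection{Main Results}

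The criterion is expressed in terms of moving frames.

\begin{definition}\label{maindef}
A frame is a smooth map $e:U\to\SL(q,\R)$ on a nonempty open set $U\subset\Omega$. Its rows $e^1,\ldots,e^q$ determine functions $u_I$ and one-forms $\theta_{jk}$ by
\[ u=\sum_{\#I=p}u_I\,e^I,\qquad de^j=\sum_{k=1}^q\theta_{jk}\,e^k, \]
where $e^I$ is the wedge product of the rows indexed by $I$. For $\lambda\in\R^q$ with $\sum_j\lambda_j=0$, write $\lambda_I:=\sum_{j\in I}\lambda_j$ and
\begin{align*}
S(e,\lambda)&:=\min\{\lambda_I \mid u_I\not\equiv0\},\\
A(e,\lambda)&:=\max\Big\{\sum_{(j,k)\in\J}(\lambda_j-\lambda_k)\ \Big|\ \bigwedge_{(j,k)\in\J}\theta_{jk}\not\equiv0\Big\}.
\end{align*}
The empty set $\J$ is allowed, so $A\geq0$. The critical exponent of $u$ is
\[ \tau_*(\Omega):=\inf\{A(e,\lambda)/S(e,\lambda)\mid S(e,\lambda)>0\}, \]
the infimum being over all $\lambda$ and all frames on all open subsets of $\Omega$.
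\end{definition}

Each pair $(e,\lambda)$ describes a Knapp-type example, namely a set of measure about $\epsilon^A$ on which some norm $\|u\|_\omega$ is $O(\epsilon^S)$. The first theorem says that these examples are the only obstruction, even at the endpoint.

\begin{theorem}\label{smooth}
The number $\tau_*(\Omega)$ belongs to a finite set of rational numbers depending only on $p,q,d$. For each $\tau>0$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\tau\le\tau_*(\Omega)$.
\item[(b)] There is a dense open set $\Omega'\subset\Omega$ such that
\[ \sup_\omega\int_E\|u(t)\|_\omega^{-\tau}dt<\infty\quad\text{for every compact }E\subset\Omega'. \]
\item[(c)] Some $\tau$-admissible weight has positive integral over every nonempty open subset of $\Omega$.
\end{enumerate}
\end{theorem}

Under the regularity assumed in \cite{sublevel}, one can also describe the weights. Nash functions and their complexity are recalled in Section~\ref{count}; polynomials are the basic example.

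\begin{theorem}\label{nash}
Let $\Omega$ be connected and let $u$ be real analytic. Then $\tau_*(U)$ has the same value $\tau_*$ for all nonempty open $U\subset\Omega$, and a $\tau$-admissible weight which is not almost everywhere zero exists if and only if $\tau\le\tau_*$.

Suppose further that $\tau_*>0$ and that $u$ is Nash of complexity at most $K$, with $K\ge2$. Then there are a number $\kappa\geq0$ and a function $w_*$, continuous and positive off a proper analytic subset $Z\subset\Omega$, with the following properties. Here $C$ depends only on $p,q,d$.
\begin{enumerate}
\item The function $w_*$ is a finite sum of fractional powers of absolute values of rational expressions in the derivatives of $u$. These expressions have order and degree at most $C$.
\item For every cube $Q$ of side $r$ and every $\omega$,
\[ \int_{\Omega\cap Q}\frac{w_*(t)\,dt}{\|u(t)\|_\omega^{\tau_*}}\le CK^Cr^\kappa . \]
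\item If $\kappa=0$, then $[w_*]_{\tau_*}\le CK^C$, and every $\tau_*$-admissible $w$ satisfies $w\le C[w]_{\tau_*}w_*$ almost everywhere.
\item If $\tau<\tau_*$, or if $\tau=\tau_*$ and $\kappa>0$, then no $\tau$-admissible weight dominates each of the others up to a constant factor.
\end{enumerate}
\end{theorem}

In particular, every nontrivial instance of \cite[Theorem~1]{sublevel} on a connected domain has exponent at most $\tau_*$. When that exponent equals $\tau_*$ and $\kappa=0$, its weight is at most $CK^Cw_*$. Although Definition~\ref{maindef} involves all frames, the proof shows that $\tau_*$ can be computed from boundedly many derivatives of $u$.

The case $p=1$ settles a matter raised in \cite[Section~7]{sublevel}, namely the Oberlin exponent of submanifolds which are not maximally curved.

\begin{corollary}\label{oberlincor}
Let $\Omega$ be connected, let $\gamma:\Omega\to\R^n$ be real analytic, and let $\tau_*$ be the critical exponent of $u=(1,\gamma)$. Given $\alpha>0$, there is a weight $w$, not almost everywhere zero, such that
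\[ \int_{\gamma^{-1}(B)}w\,dt\le|B|^\alpha\quad\text{for all compact convex }B\subset\R^n \]
if and only if $\alpha\le\tau_*/(n+1)$.
\end{corollary}

\subsection{Principal Application: Polynomial Radon-like Transforms}

Let $\phi:\R^n\times\R^d\to\R^k$ be a polynomial map with $k<n$, and suppose that $u(x,t):=d_x\phi^1\wedge\cdots\wedge d_x\phi^k$ is not identically zero. For $a\geq0$, consider
\[ T_af(x):=\int_{\R^d}f(t,\phi(x,t))\,a(x,t)\,dt . \]

\begin{theorem}\label{radon}
There are a nonzero polynomial $\Delta(x,t)$ and a rational number $\tau_\phi$ such that $u(x,\cdot)$ has critical exponent $\tau_\phi$ on $\{t\mid\Delta(x,t)\neq0\}$ whenever that set is nonempty. Let $1<r<\infty$ and let $a\geq0$ be continuous on $\{\Delta\neq0\}$.
\begin{enumerate}
\item If $r'-1\le\tau_\phi$ and $a$ has compact support in $\{\Delta\ne0\}$, then $T_a$ is bounded from $L^r(\R^{d+k})$ to $L^{rn/k}(\R^n)$.
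\item If $r'-1>\tau_\phi$, then $T_a$ is bounded between these spaces only when $a\equiv0$.
\item Suppose $r'-1=\tau_\phi$, and form $\kappa$ and $w_*(x,t)$ as in Theorem~\ref{nash} with $x$ as a parameter. If $\kappa=0$, then $T_a$ is bounded if and only if $a^{r'}/w_*$ is bounded.
\end{enumerate}
\end{theorem}

One always has $\tau_\phi\le dn/(k(n-k))$, and equality corresponds to the model operators of \cite{curvature,sublevel}. Theorem~\ref{radon} covers all the remaining operators too. These include the operators in dimensions where no curvature form is semistable, which are discussed in \cite[Section~7]{sublevel}.

\subsection{Notation and Summary}

The notation $|\cdot|$ is used for Lebesgue measure and for the Euclidean norm of a coordinate vector. A box is a product of $d$ compact intervals, some of which may be points. A solution of $d$ equations in $d$ unknowns is nondegenerate when the Jacobian is nonzero there.

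Section~\ref{tools} attaches a symbol to each pair $(e,\lambda)$ and shows that a frame with unstable symbol can be improved. This device is modeled on Simpson's iterated destabilizing modifications of filtered connections \cite{simpson}, and its engine is a theorem of Kempf \cite{kempf}. The same section contains a counting lemma for arbitrary smooth functions, which replaces the Nash hypothesis. Its proof adapts Khovanskii's use of Rolle's theorem \cite{khovanskii}.

Section~\ref{proofs} proves Theorems~\ref{smooth} and~\ref{nash}. A semistable symbol bounds the integrand of \eqref{adm} by the area element of the graph of an orthonormal frame. Rose \cite[Section~2.5]{rose} uses the area of the graph of a single normalized vector in a similar way. The Knapp-type examples are exponential balls in the style of Nagel, Stein, and Wainger \cite{nsw} and Tao and Wright \cite{tw}. Section~\ref{examples} contains examples, and Section~\ref{apps} proves the applications.

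For $p=1$ there is a parallel in complex geometry. Rubinstein, Tian, and Zhang \cite{rtz} identify an analytic threshold of the same kind on a projective manifold with the Fujita--Odaka invariant, which is an infimum of ratios $A/S$ over divisors; see also Hashimoto \cite{hashimoto}. Our notation is borrowed from that subject, but none of its results are used.

\section{Preparatory Tools and Computations}\label{tools}

\subsection{Frames and Their Symbols}

Definition~\ref{maindef} makes sense algebraically. Let $\F\supset\R$ be a field with derivations $\partial_1,\ldots,\partial_d$ vanishing on $\R$, and let $u\in\Lambda^p(\F^q)$ be nonzero and decomposable. A frame over $\F$ is an element $e\in\SL(q,\F)$. We put $de=\sum_i\partial_ie\,dt_i$ and read ``$\not\equiv0$'' as ``nonzero.'' The resulting infimum is denoted $\tau_\F$. This subsection applies both to smooth frames and to frames over $\F$.

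Let $\Theta=(\theta_{jk})=de\,e^{-1}$. A \emph{label} is either a pair $(j,k)$ or an index $i\in\{1,\ldots,d\}$. The pair $(j,k)$ carries the form $\theta_{jk}$ and has degree $\lambda_j-\lambda_k$. The index $i$ carries the form $dt_i$ and has degree $1$. For a set $\J$ of labels, let $\theta_\J$ be the wedge product of their forms in some fixed order, and let $\deg_\lambda\J$ be the sum of their degrees. When $\#\J=d$, write $\theta_\J=\eta_\J\,dt_1\wedge\cdots\wedge dt_d$. The $\eta_\J$ are the coordinates of
\[ \eta:=\bigwedge_{i=1}^d\big(\Theta(\partial_i)\oplus\mathbf e_i\big)\in\Lambda^d(\mathfrak{gl}_q\oplus\R^d), \]
where $\mathbf e_i$ is the standard basis of $\R^d$. Define
\[ A_1(e,\lambda):=\max\{\deg_\lambda\J\mid\eta_\J\not\equiv0\}. \]
Any independent family of one-forms can be completed to a basis using some of the $dt_i$. Therefore $A\le A_1$.

The \emph{support} of a frame is the list of those $I$ and $\J$ for which $u_I\not\equiv0$ and $\theta_\J\not\equiv0$. There are finitely many possible supports, and $S,A,A_1$ depend on $e$ only through its support. For a fixed support, minimizing $A$ subject to $S\geq1$ is a linear program with integer data. Hence the infima $\tau_*(\Omega)$ and $\tau_\F$ are attained and lie in a finite set $\mathcal T(p,q,d)$ of rationals. They are finite: a frame in which $u$ is a multiple of $e^1\wedge\cdots\wedge e^p$, together with $\lambda=(q-p,\ldots,q-p,-p,\ldots,-p)$, gives the upper bound $dq/(p(q-p))$.

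\begin{definition}
The symbol of $(e,\lambda)$ is the pair $(\bar u,\bar\eta)$ obtained from the coordinate vectors $(u_I)$ and $(\eta_\J)$ by keeping the entries with $\lambda_I=S$ and $\deg_\lambda\J=A_1$ and setting the others to zero.
\end{definition}

Let $L$ be the group of matrices $\ell$ of determinant one with $\ell_{jk}=0$ unless $\lambda_j=\lambda_k$. It acts on coordinate vectors as the constant changes of frame $e\mapsto\ell e$ do, that is, by $\Lambda^p(\ell^{-T})$ and $\Lambda^d(\operatorname{Ad}_\ell\oplus\operatorname{id})$. The symbol transforms in the same way under many nonconstant changes.

\begin{lemma}\label{covariance}
Let $b$ be a variable matrix of determinant one with $b_{jk}=0$ whenever $\lambda_k<\lambda_j$, and let $\ell$ be its block diagonal part. Then $(be,\lambda)$ has the same values of $S$ and $A_1$ as $(e,\lambda)$, and its symbol is $(\ell\bar u,\ell\bar\eta)$. Moreover, if $\eta_\J\not\equiv0$ and $\deg_\lambda\J=A_1$, then every label in $\J$ has degree at least $1$.
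\end{lemma}

\begin{proof}
If $\eta_\J\neq0$, any one of its forms can be exchanged for a suitable $dt_i$ without destroying independence. This proves the last assertion. It also shows that $A_1$ and $\bar\eta$ are unaffected by any alteration of the forms $\theta_{jk}$ of degree less than $1$.

The frame $be$ has matrix $b\Theta b^{-1}+db\,b^{-1}$. The second term occupies positions of degree at most $0$, so it may be ignored. The operator $\operatorname{Ad}_\ell$ preserves degrees and is invertible, while $\operatorname{Ad}_b-\operatorname{Ad}_\ell$ strictly lowers degrees. The part of $\eta$ of highest degree is therefore replaced by $\ell\bar\eta$. Similarly, each $e^j$ is a combination of the rows of $be$ with $\lambda_k\geq\lambda_j$, and the coefficients with $\lambda_k=\lambda_j$ are those of $\ell^{-1}$. So the part of $u$ with least $\lambda_I$ is replaced by $\ell\bar u$.
\end{proof}

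For a smooth frame and $\tau>0$, define
\begin{equation}\label{weight}
w_{e,\lambda,\tau}(t):=\inf_{\ell\in L(\R)}|\ell\bar u(t)|^\tau\,|\ell\bar\eta(t)| .
\end{equation}

\subsection{Tools from Geometric Invariant Theory}

Suppose $\tau=m_1/m_2$ is a positive rational in lowest terms, and set
\[ \xi:=\bar u^{\otimes m_1}\otimes\bar\eta^{\otimes m_2}. \]
This vector lies in a representation $W$ of the connected reductive group $L$. For fixed $p,q,d,\tau$, only finitely many pairs $(L,W)$ occur. Let $P_1,P_2,\ldots$ be finitely many real homogeneous polynomials of positive degree which generate the invariants of $W$. A vector is \emph{semistable} when some $P_i$ is nonzero on it, and \emph{unstable} otherwise.

Two known facts are needed. The first is that $\inf_{\ell\in L(\R)}|\ell\xi|$ is comparable to $\max_i|P_i(\xi)|^{1/\deg P_i}$ for all real $\xi$ \cite[Lemma~1]{affine}. Consequently
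\begin{equation}\label{invariants}
w_{e,\lambda,\tau}\approx\sum_i|P_i(\xi)|^{1/(m_2\deg P_i)},
\end{equation}
with constants depending only on $p,q,d,\tau$.

The second is Kempf's rational form of the Hilbert--Mumford criterion \cite[Section~4]{kempf}. It states that an unstable vector defined over a perfect field $\F$ is driven to zero by a one-parameter subgroup defined over $\F$. In our group such a subgroup can be diagonalized over $\F$, one block at a time. Thus there are $h\in L(\F)$ and $\mu\in\mathbb Z^q$ with $\sum_j\mu_j=0$ such that
\begin{equation}\label{hm}
\diag(s^{\mu_1},\ldots,s^{\mu_q})\,h\,\xi\ \text{ contains only negative powers of } s.
\end{equation}

We may take $h$ to be the value at $\xi$ of one of finitely many rational maps depending only on $(L,W)$. To see this, apply \eqref{hm} to the generic point of each irreducible component of the variety $\{P_i=0\ \forall i\}$ over $\R$. This gives a rational formula for $h$ which is valid off a proper closed subset of that component. Repeat on the closed subset; the process ends by Noetherian induction.

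\begin{proposition}\label{descent}
Let $\tau>0$ be rational. There are a frame $e$ over $\F$ and a vector $\lambda$ such that either
\begin{enumerate}
\item[(i)] $A_1(e,\lambda)<\tau S(e,\lambda)$, or
\item[(ii)] $A_1(e,\lambda)\geq\tau S(e,\lambda)$ and $\xi$ is semistable.
\end{enumerate}
The entries of $e$ are rational expressions in the derivatives of $u$, with order and degree bounded in terms of $p,q,d,\tau$. If $\tau\le\tau_\F$, then (ii) holds.
\end{proposition}

\begin{proof}
For any frame $e$, put
\[ \kappa(e):=\inf_\lambda\,(A_1-\tau S)=\inf_\lambda\ \max\{\deg_\lambda\J-\tau\lambda_I\mid u_I\eta_\J\neq0\}. \]
This quantity depends only on the support of $e$. If $\kappa(e)<0$, then (i) holds for some $\lambda$. Otherwise we are minimizing a maximum of finitely many affine functions which is bounded below, so the infimum is attained at some $\lambda$. If the corresponding $\xi$ is semistable, then (ii) holds.

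Suppose it is unstable, take $h$ and $\mu$ from \eqref{hm}, and let $e'=he$. By Lemma~\ref{covariance}, $(e',\lambda)$ has the same $A_1$ and $S$, and its symbol is $(\bar u',\bar\eta')=(h\bar u,h\bar\eta)$. Put $\mu(\J):=\sum_{(j,k)\in\J}(\mu_j-\mu_k)$. The matrix $\diag(s^{\mu_j})$ multiplies $\bar u'_I$ by $s^{-\mu_I}$ and $\bar\eta'_\J$ by $s^{\mu(\J)}$. So \eqref{hm} says that
\[ \mu(\J)-\tau\mu_I<0\quad\text{whenever }\bar u'_I\bar\eta'_\J\neq0 . \]
These pairs $(I,\J)$ are exactly the ones attaining the maximum for $e'$ at $\lambda$. Since $\deg_{\lambda+\epsilon\mu}\J=\deg_\lambda\J+\epsilon\mu(\J)$, replacing $\lambda$ by $\lambda+\epsilon\mu$ for small $\epsilon>0$ strictly decreases the maximum. Thus $\kappa(e')<\kappa(e)$.

Begin with the identity frame and iterate. No support can occur twice, so the number of steps is bounded. Each step differentiates once and applies one of finitely many rational maps, which gives the bound on order and degree. Finally, (i) implies $A<\tau S$, which is impossible when $\tau\le\tau_\F$.
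\end{proof}

\subsection{Counting Solutions}\label{count}

Let $e$ be a smooth frame on $U$ and let $E\subset U$. Define $\nu(e,E)$ to be the supremum of the number of nondegenerate solutions in $E$ of systems
\[ \Pi_1(t,e(t))=\cdots=\Pi_d(t,e(t))=0, \]
where the $\Pi_i$ are real polynomials of degree at most $4q$.

First consider Nash functions, in the sense of \cite[Section~2.2]{sublevel}. A function is Nash of complexity at most $K$ when it is a component of an analytic solution $y=F(t)$ of a square polynomial system $\pi(t,y)=0$ with two properties: the product of the degrees is at most $K$, and $\det\partial_y\pi(t,F(t))$ vanishes on no open set. It is shown there that sums, products, quotients, and derivatives of such functions have complexity at most $K^C$ when $K\geq2$.

\begin{lemma}\label{bezout}
If the entries of $e$ are Nash of complexity at most $K\geq2$ on $U$, then $\nu(e,U)\le K^{C}$, with $C=C(q,d)$.
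\end{lemma}

\begin{proof}
The functions $g_i=\Pi_i(t,e(t))$ have complexity at most $K^{C'}$; let $\pi^{(i)}$ be their defining systems. Any finite set of nondegenerate zeros of $g$ persists as a set of nondegenerate solutions of $g=c$ for small $c$. Choose $c$ outside the image of the null set on which some $\det\partial_y\pi^{(i)}$ vanishes. Each solution then lifts to a nondegenerate solution of the polynomial system formed by all the $\pi^{(i)}$ and $d$ linear equations. B\'ezout's theorem allows at most $K^{C'd}$ of these.
\end{proof}

For smooth functions we use a field of germs. Fix a nonempty open set $U_0$. By Zorn's lemma there is a maximal family $\U$ of nonempty open subsets of $U_0$ which is closed under finite intersections. An open subset of $U_0$ that meets every member of $\U$ belongs to $\U$. Let $\F_\U$ consist of the smooth functions defined on members of $\U$, two being identified when they agree on a member.

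For any such function $f$, either $\{f\neq0\}$ belongs to $\U$, or $f$ vanishes identically on a member. Hence $\F_\U$ is a field, with derivations $\partial/\partial t_i$. Any finite list of identities and inequations in $\F_\U$ holds pointwise on some member of $\U$. In particular, an ideal of $\F_\U[y_1,\ldots,y_m]$ has a zero set in $U\times\R^m$, well defined up to shrinking $U$ within $\U$.

\begin{lemma}\label{tame}
Let $Y$ be the zero set of an ideal of $\F_\U[y_1,\ldots,y_m]$, and let $g=(g_1,\ldots,g_k)$ be a list of elements of this ring. There exist $U\in\U$ and $N<\infty$ such that, for every box $R\subset U$ and every $c\in\R^k$, the set
\begin{equation}\label{fiber}
\{(t,y)\in Y\mid t\in R,\ g(t,y)=c\}
\end{equation}
has at most $N$ connected components.
\end{lemma}

\begin{proof}
We shrink $U$ within $\U$ finitely many times without comment.

\emph{Step 1: strata.} Call $g_1,\ldots,g_k$, $|y|^2$, $t_1,\ldots,t_d$, $y_1,\ldots,y_m$ the test functions. We claim that $Y$ is a finite union of manifolds
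\[ \Sigma=\{H_1=\cdots=H_\rho=0,\ G\neq0\},\qquad H_i,G\in\F_\U[y], \]
on each of which $\partial H/\partial y$ has rank $\rho$ and every sublist of the test functions has constant rank.

By Noetherian induction and decomposition into minimal primes, we may assume that the ideal is a prime $\mathfrak p$ and that the claim holds for all larger ideals. Let $\rho$ be the height of $\mathfrak p$. The Jacobian criterion in characteristic zero gives $H_1,\ldots,H_\rho\in\mathfrak p$ and $G\notin\mathfrak p$ such that $G\mathfrak p\subset(H_1,\ldots,H_\rho)$ and $G$ is divisible by a $\rho\times\rho$ minor of $\partial H/\partial y$. For each sublist $g'$ of test functions, the matrix $\partial(H,g')/\partial(t,y)$ has entries in $\F_\U[y]$. Multiply $G$ by a largest minor of this matrix not belonging to $\mathfrak p$. All larger minors vanish on $Y$, so $g'$ has constant rank on $\Sigma=Y\cap\{G\neq0\}$. The remainder of $Y$ is the zero set of $\mathfrak p+(G)$, and the claim follows. Note that $\dim\Sigma=d+m-\rho\geq d$.

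\emph{Step 2: one point from each component.} Every component of \eqref{fiber} is closed, and $|y|^2$ is proper on it. So it contains a point $z$ which minimizes $(|y|^2,t_1,\ldots,t_d,y_1,\ldots,y_m)$ lexicographically. Let $\Sigma$ be a stratum containing $z$, and let $J$ be the set of $i$ for which $t_i(z)$ is an endpoint of the $i$th side of $R$. By constant rank, the level set of $(g,t_J)$ in $\Sigma$ through $z$ is a manifold. A small connected neighborhood $M$ of $z$ in this manifold lies in the given component.

The function $|y|^2$ has a minimum on $M$ at $z$, so its differential along $M$ vanishes there. By constant rank it is constant on $M$. The same argument now applies to $t_1$, then to $t_2$, and so on. Thus $M=\{z\}$, and $(g,t_J)$ is an immersion on $\Sigma$.

It therefore suffices to bound the cardinality of
\begin{equation}\label{points}
\{(t,y)\in\Sigma\mid t\in R',\ g=c\},
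\end{equation}
where $R'$ is one of the at most $3^d$ faces of $R$, obtained by fixing $t_J$, and $(g,t_J)$ is an immersion on $\Sigma$.

\emph{Step 3: induction on $k$}, for all $m$ and all ideals at once. If $k=0$, the immersion property forces $\#J=d$ and $\rho=m$. Then $t$ is fixed, and \eqref{points} consists of nondegenerate solutions of $H=0$ in $y$. B\'ezout's theorem bounds their number.

If $k\geq1$, let $\Gamma$ be the level set of $(g_1,\ldots,g_{k-1},t_J)$ in $\Sigma$ which contains \eqref{points}. It is a manifold on which $g_k$ is an immersion. Its components are thus points, or arcs on which $g_k$ is strictly monotone. Hence each component of $\Gamma\cap\{t\in R'\}$ contains at most one point of \eqref{points}. Adjoining a variable $y_0$ and the equation $y_0G=1$ identifies $\Sigma$ with the zero set of an ideal. The induction hypothesis, applied with $g_1,\ldots,g_{k-1}$ and the box $R'$, bounds the number of these components.
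\end{proof}

\begin{corollary}\label{tamecor}
If $e$ is a smooth frame on an open set $U_0$, there is a cube $Q\subset U_0$ with nonempty interior such that $\nu(e,Q)<\infty$.
\end{corollary}

\begin{proof}
Let $y$ be the vector of coefficients of $\Pi_1,\ldots,\Pi_d$. Apply Lemma~\ref{tame} to the ideal generated by the $\Pi_i(t,e(t))$, with $g=y$. Each nondegenerate solution in $Q$ is a component of the corresponding set \eqref{fiber}.
\end{proof}

\section{Proofs of Theorems \ref{smooth} and \ref{nash}}\label{proofs}

\subsection{An Area Inequality}

\begin{proposition}\label{upper}
Let $e$ be a smooth frame on $U$, fix $\lambda$ and $\tau>0$, and put $\kappa=A_1-\tau S$. If $E\subset U$ is a Borel set contained in a cube of side $r$, then for every $\omega$,
\[ \int_E\frac{w_{e,\lambda,\tau}(t)\,dt}{\|u(t)\|_\omega^\tau}\le C(q,d)\,\nu(e,E)\,r^\kappa . \]
\end{proposition}

\begin{proof}
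Order the rows of $e$ so that $\lambda$ is nonincreasing, and apply the Gram--Schmidt process in the inner product of $\|\cdot\|_\omega$. The result is $f=be$, where $b$ is lower triangular with positive diagonal and $F:=f\omega$ is an orthogonal matrix. Since $|\det\omega|=1$, we have $\det b=1$. Lemma~\ref{covariance} shows that $(f,\lambda)$ has the same $S$, $A_1$, and weight \eqref{weight} as $(e,\lambda)$. From now on all coordinates refer to $f$, so that $|\bar u|\le\|u\|_\omega$.

Use $\ell=\diag(r^{\lambda_j})$ in \eqref{weight}. It multiplies $\bar u$ by $r^{-S}$. It multiplies $\bar\eta_\J$ by $r^{A_1-n(\J)}$, where $n(\J)$ is the number of forms $dt_i$ in $\theta_\J$. Therefore
\begin{equation}\label{pointwise}
\frac{w_{e,\lambda,\tau}}{\|u\|_\omega^\tau}\le r^\kappa\Big(\sum_{\#\J=d}r^{-2n(\J)}|\eta_\J|^2\Big)^{1/2}.
\end{equation}
Now $df\,f^{-1}=dF\,F^T$, and right multiplication by $F^T$ is an isometry of the space of matrices. So the square root in \eqref{pointwise} is the Euclidean norm of the vector of $d\times d$ minors of the Jacobian matrix of $t\mapsto(F(t),t/r)$.

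Each minor is the Jacobian of a map formed from $d$ of these coordinates. That map sends $E$ into a cube of side $2$. By the area formula, it suffices to show that almost every point has at most $\nu(e,E)$ nondegenerate preimages in $E$.

The Gram--Schmidt formulas give $F_{jk}=N_{jk}/\sqrt{G_{j-1}G_j}$. Here $G_j>0$ is the Gram determinant of the first $j$ rows of $e\omega$, with $G_0=1$, and $N_{jk}$ is a polynomial of degree $2j-1$ in the entries of $e$. For $c\neq0$, replace the equation $F_{jk}=c$ by
\[ N_{jk}^2-c^2G_{j-1}G_j=0 . \]
The left side equals $G_{j-1}G_j(F_{jk}+c)(F_{jk}-c)$, so nondegenerate solutions remain nondegenerate. The new equations have degree at most $4q$, as required.
\end{proof}

\subsection{Knapp-Type Examples}

The converse needs only the weak-type consequence of admissibility,
\begin{equation}\label{weak}
\int_{\{\|u\|_\omega\le s\}}w\,dt\le\Lambda s^\tau\quad\text{for all $s>0$ and all $\omega$},
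\end{equation}
which holds with $\Lambda=[w]_\tau$ and makes $w$ locally integrable. Given $(e,\lambda)$, call a set $\J$ of pairs \emph{extremal} when it attains the maximum defining $A$. Let $U'$ be the nonempty open set on which $\theta_\J\neq0$ for at least one extremal $\J$.

\begin{proposition}\label{lower}
Suppose $w$ satisfies \eqref{weak}.
\begin{enumerate}
\item If $\tau S>A$, then $w=0$ almost everywhere on $U'$.
\item If $\tau S=A=A_1$, then $w\le C\Lambda\,w_{e,\lambda,\tau}$ almost everywhere on $U'$, where $C=C(p,q,d,\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t_0\in U'$ and an extremal $\J$ with $\theta_\J(t_0)\neq0$. Complete the forms of $\J$ to a coframe $\vartheta_1,\ldots,\vartheta_d$ near $t_0$ using some of the $dt_i$. Let $a_i$ be the degree of $\vartheta_i$ if it comes from $\J$, and let $a_i=0$ otherwise. Extremality gives $a_i\geq0$ and $\sum_ia_i=A$. If $X_1,\ldots,X_d$ are the dual vector fields, then
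\begin{equation}\label{transverse}
\theta_{jk}(X_i)\equiv0\quad\text{whenever }\lambda_j-\lambda_k>a_i .
\end{equation}
Indeed, at a point where this failed one could replace $\vartheta_i$ by $\theta_{jk}$ and then discard the added $dt$'s. The result would be a nonzero wedge product of degree greater than $A$.

For $0<\epsilon\le1$ let $R_\epsilon=\{s\in\R^d\mid|s_i|\le c\epsilon^{a_i}\ \forall i\}$, and let $\psi_s$ be the time-one flow of $X_s=\sum_is_iX_i$. Fix a small ball $D$ centered at $t_0$, and let $\beta$ be the absolute value of the coefficient of $\vartheta_1\wedge\cdots\wedge\vartheta_d$ at $t_0$. For small $c$, the following hold.
\begin{itemize}
\item For $t\in D$, the flow lines with $s\in R_\epsilon$ stay in $2D$, and $s\mapsto\psi_s(t)$ is injective on $R_\epsilon$ with Jacobian at least $1/(2\beta)$ in absolute value.
\item For $s\in R_\epsilon$, the map $\psi_s$ has Jacobian at most $2$ on $D$, and $\psi_s(D)\supset\frac12D$.
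\end{itemize}

The rescaled frame $e_\epsilon^j:=\epsilon^{-\lambda_j}e^j$ satisfies
\[ X_se_\epsilon^j=\sum_k\Big(\sum_is_i\,\epsilon^{\lambda_k-\lambda_j}\theta_{jk}(X_i)\Big)e_\epsilon^k . \]
By \eqref{transverse}, the coefficients in parentheses are bounded on $2D$ by some $M$ independent of $\epsilon$ and of $s\in R_\epsilon$. Gr\"onwall's inequality gives $e_\epsilon(\psi_s(t))=g\,e_\epsilon(t)$ for a matrix $g$ of operator norm at most $\exp(qM)$. Take $\omega=e_\epsilon(t)^{-1}$. Since $u=\sum_I\epsilon^{\lambda_I}u_Ie_\epsilon^I$, we obtain
\[ \|u(\psi_s(t))\|_\omega\le\exp(pqM)\,\epsilon^S\Big(\sup_{2D}|\bar u|+o(1)\Big) \]
as $\epsilon\to0$, uniformly for $t\in D$ and $s\in R_\epsilon$.

Now \eqref{weak} and the first property bound $\int_{R_\epsilon}w(\psi_s(t))\,ds$. Integrating over $t\in D$ and using the second property gives
\begin{equation}\label{knapp}
(2c)^d\epsilon^A\int_{\frac12D}w\le4\beta\Lambda|D|\exp(\tau pqM)\,\epsilon^{\tau S}\Big(\sup_{2D}|\bar u|+o(1)\Big)^\tau .
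\end{equation}
Part 1 follows by letting $\epsilon\to0$.

In part 2, every extremal set has $d$ elements, since otherwise completing it would give $A_1>A$. By Lemma~\ref{covariance}, all $a_i\geq1$. Thus $R_\epsilon$ shrinks to the origin, and we may take $c=1$ once $\epsilon$ is small. Choose the extremal set $\J$ so as to maximize $|\eta_\J(t_0)|$. Cramer's rule then gives $|\theta_{jk}(X_i)|\le1$ at $t_0$ whenever $\lambda_j-\lambda_k=a_i$. So $M=2d$ works when $D$ and then $\epsilon$ are small. Also $\beta\le|\bar\eta(t_0)|$. Letting $\epsilon\to0$ in \eqref{knapp} and then shrinking $D$, we find that
\[ w(t_0)\le C\Lambda|\bar u(t_0)|^\tau|\bar\eta(t_0)| \]
at every Lebesgue point $t_0\in U'$.

Finally, $U'$ is the set where the component of $\bar\eta$ in $\Lambda^d(\mathfrak{gl}_q)$ is nonzero. Hence neither $U'$ nor the hypothesis changes when $e$ is replaced by $\ell e$ for a constant $\ell\in L(\R)$. Taking the infimum over $\ell$ completes the proof.
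\end{proof}

\subsection{Completion of the Proofs}

\begin{proof}[Proof of Theorem \ref{smooth}]
It has already been shown that $\tau_*(\Omega)\in\mathcal T(p,q,d)$. If (b) holds, exhaust $\Omega'$ by compact sets $E_j$; then $\sum_jc_j\mathbf 1_{E_j}$ satisfies (c) for sufficiently small $c_j>0$. Part 1 of Proposition~\ref{lower} shows that (c) implies (a).

Assume (a), and let $U_0\subset\Omega$ be any nonempty open set. Form the field $\F=\F_\U$ inside $U_0$. The Pl\"ucker relations show that $u$ is decomposable over $\F$. Every frame over $\F$ is represented by a smooth frame with the same support, so $\tau_\F\geq\tau_*(\Omega)\geq\tau$.

Apply Proposition~\ref{descent} with exponent $\tau_\F$. It gives a pair $(e,\lambda)$ for which some $P_i(\xi)$ is nowhere zero on a member of $\U$. By Corollary~\ref{tamecor}, that member contains a cube $Q$ with nonempty interior and $\nu(e,Q)<\infty$. By \eqref{invariants}, $w_{e,\lambda,\tau_\F}$ is bounded below on $Q$. Proposition~\ref{upper} now shows that $\mathbf 1_Q$ is $\tau_\F$-admissible, and H\"older's inequality shows that it is $\tau$-admissible. The union of the interiors of all such cubes is dense, and (b) holds for this set.
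\end{proof}

\begin{proof}[Proof of Theorem \ref{nash}]
Let $\F$ be the fraction field of the ring of real analytic functions on $\Omega$. A frame over $\F$ defines a smooth frame off a proper analytic subset, with the same support on every open set. Hence $\tau_*(U)\le\tau_\F$ for all $U$. If $\tau>\tau_\F$, apply part 1 of Proposition~\ref{lower} to a pair attaining $\tau_\F$. The set $U'$ has full measure by analyticity, so every $w$ satisfying \eqref{weak} vanishes almost everywhere.

Suppose $\tau_\F>0$. Take $(e,\lambda)$ from Proposition~\ref{descent} with exponent $\tau_\F$, put $\kappa=A_1-\tau_\F S\geq0$, and let $w_*$ be the right side of \eqref{invariants}. Let $Z$ be the zero set of the product of all denominators involved and the numerator of one nonzero $P_i(\xi)$. As in the preceding proof, every nonempty open set contains a cube whose indicator function is $\tau_\F$-admissible. Theorem~\ref{smooth} then gives $\tau_*(U)\geq\tau_\F$. Together with H\"older's inequality, this proves the first paragraph of the theorem.

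Because $\tau_*\in\mathcal T(p,q,d)$, all constants in Section~\ref{tools} depend only on $p,q,d$. This proves property 1. If $u$ is Nash, the entries of $e$ have complexity at most $K^C$ on $\Omega\setminus Z$, so property 2 follows from Lemma~\ref{bezout} and Proposition~\ref{upper}.

If $\kappa=0$, letting $r\to\infty$ bounds $[w_*]_{\tau_*}$. In this case $A_1=\tau_*S\le A\le A_1$, so part 2 of Proposition~\ref{lower} applies and gives property 3.

For property 4, let $w_0$ be any $\tau$-admissible weight and let $t_0\notin Z$ be one of its Lebesgue points. For small cubes $Q_r$ of side $r$ centered at $t_0$, property 2 and H\"older's inequality give $[\mathbf 1_{Q_r}]_\tau=O(r^\delta)$, where
\[ \delta=\kappa\tau/\tau_*+d(1-\tau/\tau_*)>0 . \]
The weight $\sum_{j\geq j_0}2^{j\delta/2}\mathbf 1_{Q_{2^{-j}}}$ is therefore admissible. It tends to infinity at $t_0$, so no multiple of $w_0$ dominates it.
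\end{proof}

The proof also gives a procedure for finding $\tau_*$ when $u$ is analytic. Run the iteration of Proposition~\ref{descent} for each positive $\tau\in\mathcal T(p,q,d)$. Outcome (i) shows that $\tau>\tau_*$. Outcome (ii) produces a nontrivial $\tau$-admissible weight, and so shows that $\tau\le\tau_*$.

\section{Examples}\label{examples}

\subsection{An example beyond block decompositions}\label{heat}

Fix $n\geq4$. Define the heat polynomials $h_j$ by $\sum_jh_j(t)z^j=\exp(t_1z+t_2z^2)$, and let $u=(h_0,\ldots,h_n)$ on $\R^2$, so that $p=1$ and $q=n+1$. We claim that $\tau_*=6/n$ and that the $\tau_*$-admissible weights are exactly the essentially bounded ones.

For $0\le j\le n$, let $e^j$ be the vector of coefficients of $z^j\exp(t_1z+t_2z^2)$ modulo $z^{n+1}$. Then $u=e^0$ and
\[ de^j=dt_1\,e^{j+1}+dt_2\,e^{j+2}, \]
where $e^j=0$ for $j>n$. With $\lambda_j=n/2-j$ we have $S=n/2$ and $A=A_1=3$, so $\tau_*\le6/n$. The symbol is constant and $L$ is the diagonal group. For $\ell\in L$, put $x_j=\log|\ell_j/\ell_{j+1}|$. The coordinates $\theta_{j,j+1}\wedge\theta_{k,k+2}$ of $\bar\eta$ give
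\begin{equation}\label{heatineq}
\log\big(|\ell\bar u|^{6/n}|\ell\bar\eta|\big)\geq\max_jx_j+\max_k(x_k+x_{k+1})-\sum_{j=0}^{n-1}\frac{6(n-j)}{n(n+1)}x_j .
\end{equation}
Set $\beta_{-1}=0$, and for $0\le j\le n-1$ set
\[ \beta_j=\frac{2(n-1-j)}{n(n-1)},\qquad\alpha_j=\frac{6(n-j)}{n(n+1)}-\beta_j-\beta_{j-1}. \]
Both sequences sum to $1$, and $\beta_{n-1}=0$. They are nonnegative, since $\alpha_0=\frac6{n+1}-\frac2n$ and
\[ \alpha_j=\frac{2[(n-j)(n-5)+n+1]}{n(n^2-1)}\quad\text{for }j\geq1 . \]
Bounding the two maxima in \eqref{heatineq} below by the averages with coefficients $\alpha_j$ and $\beta_k$ shows that the right side is nonnegative. Thus $w_{e,\lambda,6/n}$ is a positive constant. Proposition~\ref{upper}, with $\kappa=0$, yields
\[ \sup_\omega\int_{\R^2}\|u(t)\|_\omega^{-6/n}dt<\infty, \]
and Proposition~\ref{lower} gives the rest of the claim.

By contrast, \cite[Theorem~1]{sublevel} produces no nontrivial weight for this $u$, for any block decomposition and any exponent. For $p=1$, a block decomposition is a flag $V_j(t)$ with formal degrees $D_j$ such that $V_j(t)$ is annihilated by all derivatives of $u$ of order less than $D_j$. Let $\bar D$ be the mean of the degrees, counted with multiplicity. In the hypothesis of that theorem, replace the matrix $M$ by $\rho M$ and multiply the basis vectors at level $j$ by $\rho^{\bar D-D_j}$. The two sides scale by $\rho^{2\sigma}$ and $\rho^{\bar D}$, so a nonzero weight requires $2\sigma=\bar D$.

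The derivatives of $u$ of order less than $D$ span $e^0,\ldots,e^{2D-2}$. Hence, if the degrees are listed in increasing order and numbered from $0$, the $i$th is at most $\lfloor(i+1)/2\rfloor$. It follows that $\bar D\le(n+1)/4$. The resulting exponent is $1/\sigma\geq8/(n+1)>6/n$, so the weight vanishes almost everywhere by Theorem~\ref{nash}.

\subsection{Gressman's degenerate example}

Section~5.3 of \cite{sublevel} concerns a $4$-form on $\R^8$ depending on $t\in\R^3$. It is $u=e^1\wedge\cdots\wedge e^4$, where the frame is determined by $e(0)=I$ and
\begin{align*}
de^1&=dt_2\,e^6+dt_3\,e^7+dt_1\,e^8,&de^2&=dt_2\,e^5+dt_1\,e^6,\\
de^3&=dt_1\,e^5+dt_3\,e^6+dt_2\,e^7,&de^4&=dt_3\,e^5+dt_1\,e^7,\\
de^{4+i}&=dt_i\,e^8\quad(i=1,2,3),&de^8&=0 .
\end{align*}
It is proved there that Lebesgue measure is $\tau$-admissible for $6/5\le\tau\le4/3$. Take $\lambda=(2,3,2,3,2,1,1,0)-\frac74(1,\ldots,1)$. Then $S=3$. The largest degrees at which $dt_1,dt_2,dt_3$ occur are $2,1,1$, so $A=A_1=4$. Consequently $\tau_*=4/3$, and Gressman's upper exponent is sharp, even locally and with weights. Since the symbol is constant, Proposition~\ref{lower} also shows that Lebesgue measure is the largest weight at that exponent, up to a constant factor.

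\section{Radon-like Transforms and the Oberlin Condition}\label{apps}

We use the linear case of Gressman's testing theorem \cite[Theorem~1]{testing}, together with the identification of the coarea measure with $dt$ in \cite[Proposition~1]{curvature}. Let $\phi$ be polynomial and $1<r<\infty$. Let $a\geq0$ be continuous on an open set where $u\neq0$, and zero elsewhere. Then $T_a$ is bounded from $L^r$ to $L^{rn/k}$ if and only if
\begin{equation}\label{test}
\sup_x\ \sup_\omega\int\frac{a(x,t)^{r'}\,dt}{\|u(x,t)\|_\omega^{r'-1}}<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{radon}]
Work over $\F=\R(x,t)$ with the derivations $\partial/\partial t_i$, and put $\tau_\phi=\tau_\F$. Fix a pair attaining $\tau_\F$. If $\tau_\F>0$, fix also the pair $(e,\lambda)$ supplied by Proposition~\ref{descent} with exponent $\tau_\F$, and define $\kappa$ and $w_*$ from it as before. Let $\Delta$ be the product of the numerators and denominators of all nonzero elements among the following: the entries of these frames, their coordinates $u_I$, the coefficients of their forms $\theta_\J$, and the $P_i(\xi)$.

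Whenever $\Delta(x,\cdot)\not\equiv0$, the frames specialize to smooth frames on $\{\Delta(x,\cdot)\neq0\}$ with unchanged supports. The function $w_*$ is continuous and positive on $\{\Delta\neq0\}$, and Lemma~\ref{bezout} bounds $\nu$ uniformly in $x$. As in the proof of Theorem~\ref{nash}, Propositions~\ref{upper} and~\ref{lower} show that each such slice has critical exponent $\tau_\phi$.

Proposition~\ref{upper} and H\"older's inequality give \eqref{test} in case 1. In case 2, \eqref{test} and Proposition~\ref{lower} force $a$ to vanish almost everywhere on each slice, and hence everywhere by continuity. In case 3, the two propositions show that \eqref{test} is equivalent to an inequality $a^{r'}\le Cw_*$ with $C$ independent of $x$.
\end{proof}

For instance, Section~\ref{heat} shows that
\[ f\mapsto\int_{\R^2}f\Big(t,\sum_{j=0}^nx_jh_j(t)\Big)dt \]
maps $L^r(\R^3)$ to $L^{(n+1)r}(\R^{n+1})$ when $r=1+n/6$. No smaller $r$ is possible, even after localization.

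\begin{proof}[Proof of Corollary \ref{oberlincor}]
Put $\tau=(n+1)\alpha$. We show that the stated condition is equivalent, up to constants, to \eqref{weak}. The set $B=\{x\mid\|(1,x)\|_\omega\le s\}$ is compact and convex. The cone over $\{1\}\times B$ has volume $|B|/(n+1)$ and lies in an ellipsoid of volume $Cs^{n+1}$. Thus the stated condition implies \eqref{weak}.

Conversely, by John's theorem it is enough to test ellipsoids $B=\{|M^{-1}(x-x_0)|\le1\}$. There is an $\omega$ with $|\det\omega|=1$ such that
\[ \|(1,x)\|_\omega^2=|\det M|^{2/(n+1)}\big(1+|M^{-1}(x-x_0)|^2\big), \]
so \eqref{weak} implies the stated condition for a multiple of $w$. The proof of Theorem~\ref{nash} shows that a nontrivial weight satisfying \eqref{weak} exists exactly when $\tau\le\tau_*$.
\end{proof}

\section{Concluding Remarks}

\begin{itemize}
\item For $u$ which is merely smooth, Theorem~\ref{smooth} gives the unweighted estimate away from a closed nowhere dense set. It does not decide what happens at a prescribed point of that set, or for weights carried by it. For Nash $u$, the weight $w_*$ gives an estimate across the exceptional set.
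\item Below the critical exponent, the bounds obtained here are local. On an unbounded domain, \cite[Theorem~1]{sublevel} can give global information at such exponents which is not reproved here; the range $6/5\le\tau<4/3$ in the second example is an instance. By Theorem~\ref{nash}, there is no largest weight at those exponents.
\item Theorem~\ref{smooth} removes the algebraic hypothesis from the sublevel problem, but not from the testing theorem, whose proof uses polynomials of unbounded degree. The endpoint problem for smooth model Radon-like transforms raised in \cite{curvature} is therefore not resolved by this paper.
\end{itemize}

\end{document}
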